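\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Expl}[Thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}[1]{{\rm E}(#1)}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\rho}{\varrho}

\title[Hyperconvex Metrics, Buildings and Lattices]{Hyperconvex Metrics on Symmetric Spaces, Buildings and Their Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We determine which uniform lattices in products of symmetric spaces and Euclidean buildings act properly and coboundedly on a hyperconvex metric space. In particular, for $n=3$ and $n\ge 5$, no uniform lattice in $\SL_n$ over a local field does so, as Haettel expected. Up to quasi-isometry the answer is different: such a product is quasi-isometric to a hyperconvex space if and only if its Weyl group has no factor of exceptional type.

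The obstruction behind the second result is that a top-dimensional quasiflat can only branch along weakly externally hyperconvex hyperplanes of $l_\infty^n$. It also shows that an amalgam of two Helly groups over an infinite cyclic group need not be Helly.
\end{abstract}

\maketitle

\section{Introduction}

Many groups with features of non-positive curvature act properly and coboundedly on hyperconvex metric spaces. Among them are hyperbolic groups \cite{Lan}, Garside groups \cite{HO} and mapping class groups \cite{HHP}. For uniform lattices in semisimple groups, such actions have been constructed in most classical cases, but the special linear and the exceptional groups were left open. We decide all cases, both for actions and up to quasi-isometry.

A metric space $(Y,d)$ is \emph{coarsely hyperconvex} if there is a constant $c\ge 0$ such that the closed balls $B(y_i,r_i+c)$ have a common point whenever $d(y_i,y_j)\le r_i+r_j$ for all $i,j$. It is \emph{hyperconvex}, or \emph{injective}, if one can take $c=0$. A group is \emph{coarsely injective} if it has a metrically proper and cobounded isometric action on a hyperconvex space. This class contains the \emph{Helly groups} of \cite{CCGHO}, which act geometrically on a graph in which every family of pairwise intersecting balls has a common vertex.

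By a \emph{model space} we mean a product $X=X_1\times\dots\times X_l$ of irreducible symmetric spaces of non-compact type and irreducible Euclidean buildings. Buildings are simplicial, thick and locally finite and have a cocompact automorphism group. The number of chambers containing a panel is assumed to depend only on the type of the panel, which is automatic except for trees. The \emph{type} of $X_j$ is the Coxeter type of its finite Weyl group. Thus $C_n$ and $BC_n$ count as $B_n$, and we have $A_1=B_1$ and $A_3=D_3$. The types $G_2,F_4,E_6,E_7,E_8$ are \emph{exceptional}. A \emph{uniform lattice} of $X$ is a group acting geometrically on $X$ and preserving the factors and the types of the points at infinity. This includes the uniform lattices in connected semisimple algebraic groups over local fields, and any group acting geometrically on $X$ has such a subgroup of finite index.

Haettel \cite{Hae2} showed that if $\Gamma$ is a uniform lattice in a classical semisimple group with $k$ factors of type $\SL$, in characteristic different from $2$, then $\Gamma\times\Z^k$ is coarsely injective; for buildings see also \cite{CCHO,Hir,Hae3}. Following Hoda's work on crystallographic groups \cite{Hod}, he proved that the locally compact group $\SL_n(\mathbb{K})$ over such a field is not coarsely injective if $n=3$ or $n\ge 5$. This statement does not pass to lattices, and he expressed the expectation that it holds for them as well. Our first result confirms this.

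\begin{Thm}\label{thm:lattices}
Let $\Gamma$ be a uniform lattice of a model space $X$ and let $k\ge 0$. Then $\Gamma\times\Z^k$ is coarsely injective if and only if $X$ has no exceptional factor and at most $k$ factors of type $A_n$ with $n\notin\{1,3\}$. In particular, $\Gamma$ is coarsely injective if and only if every factor has type $B_n$ with $n \ge 1$ or $D_n$ with $n\ge 3$.
\end{Thm}

The buildings need not be algebraic. For instance, no group acting geometrically on a thick building of type $\tilde A_2$ is Helly. One might expect the obstruction to be visible in the coarse geometry of $X$. This is so for the exceptional types, but not for type $A_n$.

\begin{Thm}\label{thm:qi}
A model space is quasi-isometric to a hyperconvex metric space if and only if it has no exceptional factor.
\end{Thm}

Thus a uniform lattice in $\SL_3(\R)$ is quasi-isometric to a hyperconvex space, although none of its subgroups of finite index is coarsely injective.

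The negative part of Theorem~\ref{thm:qi} comes from an idea of Miesch and Pav\'on \cite{MP}. A non-empty set $A\subset Y$ is \emph{weakly externally hyperconvex} if it meets $\bigcap_i B(y_i,r_i)$ whenever $d(y_i,y_j)\le r_i+r_j$, $d(y_i,A)\le r_i$, and at most one of the centers lies outside $A$. They proved that a gluing of two spaces $l_\infty^n$, $l_\infty^m$ along a proper linear subspace can only be hyperconvex if this subspace is weakly externally hyperconvex. They also showed that the linear hyperplanes of $l_\infty^n$ with this property are exactly
\begin{equation}\label{eq:mirrors}
\{x_i=0\},\qquad \{x_i=x_j\},\qquad \{x_i=-x_j\}\qquad (i\ne j);
\end{equation}
see \cite[Lemma~4.11 and Theorem~4.7]{MP}. These are the mirrors of the root system $B_n$. We show that in the top dimension this restriction on gluings survives quasi-isometries.

For a linear hyperplane $V\subset\R^n$ put
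\[
T_V:=(\R^n\times\{0\})\cup(V\times[0,\infty))\subset\R^{n+1}.
\]
A quasi-isometric embedding $f\colon\R^n\to Y$ \emph{branches along} $V$ if there are constants $L,C$ such that, for every $p\in\R^n$, the map $x\mapsto f(p+x)$ extends to an $(L,C)$-quasi-isometric embedding of $T_V$.

\begin{Thm}\label{thm:branching}
Let $Y$ be a metric space of asymptotic rank at most $n$ which is quasi-isometric to a hyperconvex space, and let $f\colon\R^n\to Y$ be a quasi-isometric embedding. Then there is a linear isomorphism $\R^n\to l_\infty^n$ that maps every hyperplane along which $f$ branches to a weakly externally hyperconvex hyperplane. In particular, $f$ branches along at most $n^2$ hyperplanes.
\end{Thm}

The bound is attained in type $B_n$. Branching flats were used as an obstruction to coarse medians by Haettel \cite{Hae1} and by Munro and Petyt \cite{MuP}; in that setting only the type $A_1\times\dots\times A_1$ survives. A manuscript entitled \emph{Quasiflats in injective metric spaces} is cited in \cite{BBP}. We have not seen it, and it may overlap with Sections~\ref{sec:dimension} and~\ref{sec:branching}.

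Finally, it is asked in \cite[Section~9]{CCGHO} whether the class of Helly groups is closed under amalgamation over infinite cyclic subgroups. Theorem~\ref{thm:branching} gives a negative answer.

\begin{Cor}\label{cor:amalgam}
There is an amalgam of two Helly groups over an infinite cyclic group which is not quasi-isometric to any hyperconvex metric space.
\end{Cor}

\section{Hyperconvex Spaces of Finite Combinatorial Dimension}\label{sec:dimension}

We begin with the facts on injective hulls that we need, and then show that a disc of top dimension lies locally in the hull of a finite set. We write $B(A,r)$ for the closed $r$-neighborhood of a set $A$.

The following can be found in \cite{Lan}. A hyperconvex subset of a metric space is a $1$-Lipschitz retract of it. A hyperconvex space $H$ carries a continuous map $\sigma\colon H\times H\times[0,1]\to H$ such that $\sigma(x,y,\cdot)$ is a geodesic from $x$ to $y$. Every metric space $Y$ is contained in a hyperconvex space $\E Y$, its \emph{injective hull}, to which isometric actions on $Y$ extend. If $Y\subset H$ and $H$ is hyperconvex, the inclusion extends to an isometric embedding $\E Y\to H$. For a finite metric space $Z$, the hull $\E Z$ is the union of the bounded faces of the polyhedron
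\begin{equation}\label{eq:hull}
\{g\in l_\infty(Z): g(z)+g(z')\ge d(z,z')\text{ for all }z,z'\in Z\}.
\end{equation}
If $Y$ is coarsely hyperconvex, then $\E Y$ lies within bounded distance of $Y$; see \cite{CCGHO}.

The \emph{combinatorial dimension} of $Y$ is the supremum of $\dim\E Z$ over the finite sets $Z\subset Y$. Let $I:=\{\pm1,\dots,\pm(n+1)\}$. Following J{\o}rgensen and Lang \cite{JL}, a pseudometric $d$ is \emph{$(n,\delta)$-hyperbolic} if for all points $(y_i)_{i\in I}$ there is a permutation $\alpha\ne-\mathrm{id}$ of $I$ with
\[
\sum_{i\in I}d(y_i,y_{-i})\le\sum_{i\in I}d(y_i,y_{\alpha(i)})+2\delta .
\]
If $\delta_m\to0$, a pointwise limit or ultralimit of $(n,\delta_m)$-hyperbolic pseudometrics is $(n,0)$-hyperbolic.

The \emph{asymptotic rank} of $Y$ is the supremum of all $n$ such that some asymptotic cone of $Y$ contains a bi-Lipschitz copy of a compact subset of $\R^n$ of positive measure. It is a quasi-isometry invariant. For a proper cocompact CAT(0) space it equals the maximal dimension of a flat \cite{Kle}.

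\begin{Thm}[Dress \cite{Dre}, J{\o}rgensen--Lang \cite{JL}]\label{thm:JL}
The following hold:
\begin{enumerate}[(i)]
\item A metric space has combinatorial dimension at most $n$ if and only if it is $(n,0)$-hyperbolic. In this case the same is true of its injective hull.
\item A hyperconvex space of asymptotic rank at most $n$ is $(n,\delta)$-hyperbolic for some $\delta$.
\item An $(n,0)$-hyperbolic normed space of dimension $n$ is linearly isometric to $l_\infty^n$.
\end{enumerate}
\end{Thm}

\begin{Lem}\label{lem:dimension}
Let $H$ be hyperconvex of combinatorial dimension at most $n$. Then every compact set $C\subset H$ has covering dimension at most $n$.
\end{Lem}

\begin{proof}
Let $Z$ be a finite $\eps$-net of $C$. A $1$-Lipschitz retraction of $H$ onto a copy of $\E Z$ containing $Z$ moves the points of $C$ by at most $2\eps$. Hence, for every $\eps>0$, the set $C$ maps continuously to a polyhedron of dimension at most $n$ with fibers of diameter at most $4\eps$. This implies the claim.
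\end{proof}

The next lemma is in the spirit of the arguments on top-dimensional discs in \cite{KL} for buildings and in \cite{Bow} for median spaces.

\begin{Lem}\label{lem:absorption}
Let $H$ be hyperconvex of combinatorial dimension at most $n$ and let $K\subset H$ be compact and hyperconvex. Suppose that $D\subset H$ is homeomorphic to a closed $n$-ball and that its boundary sphere $\partial D$ lies in $B(K,\eps)$. Then $D\setminus B(\partial D,2\eps)\subset K$.
\end{Lem}

\begin{proof}
Let $\pi\colon H\to K$ be a $1$-Lipschitz retraction. It moves the points of $\partial D$ by at most $2\eps$. Define
\[
g\colon D\times[0,1]\to H,\qquad g(y,t):=\sigma(y,\pi(y),t),
\]
and let $S$ be the $n$-sphere bounding $D\times[0,1]$.

Assume that some point of $D$ lies outside the closed set $K\cup B(\partial D,2\eps)$. Choose a small open $n$-cell $U\subset D$ around it which misses this set. Then $g(S)$ is the disjoint union of $U$ and the compact set $R:=g(S\setminus(U\times\{0\}))$. Collapsing $R$ to a point gives a continuous map $\varphi\colon g(S)\to S^n$. The composition $\varphi\circ g|_S$ collapses the complement of an open cell, so it has degree $\pm1$.

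By Lemma~\ref{lem:dimension}, the image of $g$ has dimension at most $n$. Therefore every map from a closed subset of it to $S^n$ extends over all of it \cite[Chapter~VI]{HW}. It follows that $\varphi\circ g|_S$ extends over the ball $D\times[0,1]$, a contradiction.
\end{proof}

\section{Branching along Weakly Externally Hyperconvex Hyperplanes}\label{sec:branching}

We call a subset of $l_\infty^n$ an \emph{open root polyhedron} if it is given by finitely many inequalities of the form $\pm x_i<C$ or $\pm x_i\pm x_j<C$. By \cite[Theorem~1.4]{MP}, the non-empty ones are the interiors of the full-dimensional weakly externally hyperconvex convex polyhedra. They enter the next proof as cells of injective hulls; compare \cite[Remark~4.3]{MP}.

\begin{Prop}\label{prop:branching}
Let $V\subset\R^n$ be a linear hyperplane. Suppose that $\rho$ is an $(n,0)$-hyperbolic metric on $T_V$ which induces the usual topology and restricts to the $l_\infty$-metric on $\R^n$. Then $V$ is one of the hyperplanes \eqref{eq:mirrors}.
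\end{Prop}

\begin{proof}
By Theorem~\ref{thm:JL}, the injective hull $H$ of $(T_V,\rho)$ has combinatorial dimension at most $n$. We proceed in three steps.

\medskip
\noindent\textit{Step I.}
Let $T$ and $\partial T$ be the intersections of $T_V$ with the closed Euclidean unit ball and with the unit sphere of $\R^{n+1}$. Then $T$ consists of three half-balls, any two of which form a topological $n$-ball with boundary in $\partial T$. Choose $\eps>0$ with $3\eps<\rho(0,\partial T)$, a finite $\eps$-net $Z$ of $\partial T$, and a copy $K\subset H$ of $\E Z$ containing $Z$. Lemma~\ref{lem:absorption} gives
\begin{equation}\label{eq:absorbed}
\{y\in T:\rho(0,y)<\eps\}\subset K .
\end{equation}
The cube $U:=(-\eps,\eps)^n\subset\R^n$ is connected and misses $\partial T$, so it lies in $T\setminus\partial T$ and hence in $K$. Let $B$ be the open ball of radius $\eps$ about $0$ in $K$. Then $U\subset B$, and $U$ is closed in $B$ because the boundary of the cube has distance $\eps$ from $0$.

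\medskip
\noindent\textit{Step II.}
Regard $K$ as the complex of bounded faces of \eqref{eq:hull}, and let $P$ be the relative interior of an $n$-dimensional face. Since $\dim K\le n$, the set $P$ is open in $K$. Its affine hull is defined by equations $g(z)+g(z')=d(z,z')$. Solving them, we find $n$ free coordinates $x_1,\dots,x_n$ among the $g(z)$ such that every coordinate is constant or of the form $\pm x_i+\text{const}$. The free coordinates identify the affine hull isometrically with $l_\infty^n$, and they identify $P\cap B$ with an open root polyhedron.

Suppose that $P$ meets $U$. The set $P\cap U$ is open in $U$, so it is open in $P$ by invariance of domain. It is also closed in the convex set $P\cap B$. Hence $P\cap U=P\cap B$. This open subset of $U\subset l_\infty^n$ is therefore isometric to an open root polyhedron. By a theorem of Mankiewicz \cite{Man}, an isometry between connected open subsets of normed spaces extends to an affine isometry. The linear isometries of $l_\infty^n$ are the signed permutations of the coordinates. Thus $P\cap U$ is an open root polyhedron in the coordinates of $U$ as well.

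\medskip
\noindent\textit{Step III.}
Let $U'$ be the union of the finitely many sets $P\cap U$. By Step~II it is open in $K$. The set $U\setminus U'$ lies in the $(n-1)$-skeleton of $K$ and so has Hausdorff dimension less than $n$. Hence $U'$ is dense in $U$, and $U\setminus U'$ is covered by the boundaries of finitely many open root polyhedra.

Let $x\in V\cap U$. For small $t>0$ the point $(x,t)$ lies in $K\setminus U$ by \eqref{eq:absorbed}, and it tends to $x$ as $t\to0$. Since $U'$ is open in $K$, we get $x\notin U'$. So $V\cap U$ is covered by finitely many translates of the hyperplanes \eqref{eq:mirrors}, and $V$ must be one of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:branching}]
We may assume that $Y$ is hyperconvex. It is then $(n,\delta)$-hyperbolic by Theorem~\ref{thm:JL}. Fix a non-principal ultrafilter $\omega$ on the positive integers $m$ and put
\[
\rho(x,y):=\lim_\omega\tfrac1m\,d(f(mx),f(my)).
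\]
This is an $(n,0)$-hyperbolic metric on $\R^n$ which is bi-Lipschitz equivalent to the Euclidean one. By Kirchheim's metric differentiation theorem \cite{Kir}, there are a point $p\in\R^n$ and a norm $\|\cdot\|$ such that
\[
\|x-y\|=\lim_{m\to\infty}m\,\rho\bigl(p+\tfrac xm,p+\tfrac ym\bigr)\qquad\text{for all }x,y\in\R^n .
\]
This norm is $(n,0)$-hyperbolic. By Theorem~\ref{thm:JL}, it becomes the $l_\infty$-norm after a linear change of coordinates, which we now fix.

Suppose that $f$ branches along $V$. Let $f_m\colon T_V\to Y$ be $(L,C)$-quasi-isometric embeddings extending $x\mapsto f(mp+x)$. For $x,y\in T_V$ put
\[
\rho'(x,y):=\lim_\omega\tfrac1m\,d(f_m(mx),f_m(my)),\qquad
\rho''(x,y):=\lim_\omega m\,\rho'\bigl(\tfrac xm,\tfrac ym\bigr).
\]
Both are $(n,0)$-hyperbolic metrics on $T_V$, bi-Lipschitz equivalent to the Euclidean one. For $x,y\in\R^n$ we have $\rho'(x,y)=\rho(p+x,p+y)$ and hence $\rho''(x,y)=\|x-y\|_\infty$. Now apply Proposition~\ref{prop:branching} to $\rho''$.
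\end{proof}

The following example proves Corollary~\ref{cor:amalgam}.

\begin{Expl}
Let $\Gamma_1$ be the semidirect product of $\Z^2$ with the group of signed permutations of the two coordinates, and let $\Gamma_2:=\Z^2$. Both act geometrically on the Helly graph with vertex set $\Z^2$ in which points at $l_\infty$-distance $1$ are adjacent. Let $\Gamma:=\Gamma_1*_{\Z}\Gamma_2$ be obtained by identifying the translation $(2,1)\in\Gamma_1$ with $(1,0)\in\Gamma_2$.

Let each $\Gamma_i$ act on a Euclidean plane, the second one rescaled by $\sqrt5$. By \cite[Theorem~II.11.18]{BH}, the group $\Gamma$ acts geometrically on a $2$-dimensional CAT(0) space made of copies of these planes, joined by flat strips according to the Bass--Serre tree. So $\Gamma$ has asymptotic rank $2$. A strip is attached to the plane of $\Gamma_1$ along each $\Gamma_1$-translate of an axis of $(2,1)$. Together with one half of the next plane it forms a flat half-plane, whose union with the plane of $\Gamma_1$ is convex. Hence the plane of $\Gamma_1$ branches along the lines of slopes $2,\frac12,-2,-\frac12$.

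These four lines have cross-ratio $\frac{16}{25}$. The four lines \eqref{eq:mirrors} in $l_\infty^2$ have cross-ratio $-1$, $2$ or $\frac12$, depending on their order. By Theorem~\ref{thm:branching}, the group $\Gamma$ is not quasi-isometric to a hyperconvex space.
\end{Expl}

\section{The Case of Symmetric Spaces and Buildings}\label{sec:spaces}

We first recall some standard facts; see \cite{KL,KLM,Par}. Let $M=X\times\R^k$, where $X$ is a model space, and let $N$ be the rank of $M$. Buildings carry their complete system of apartments. We write $|xy|$ for the CAT(0) distance and $\partial M$ for the boundary at infinity with the cone topology.

The maximal flats of $M$ are the images of isometric \emph{charts} $F\colon\R^N\to M$. Coordinate changes are compositions of translations with elements of the finite Weyl group $W$, which acts trivially on $\R^k$. Any two points of $M\cup\partial M$ lie in the closure of a maximal flat. Fix a closed Weyl chamber $S\subset\R^N$. For $x=F(u)$ and $y=F(v)$, the \emph{vector distance} $\Delta(x,y)$ is the point of $S$ in the $W$-orbit of $v-u$. The map $\Delta(x,\cdot)$ is $1$-Lipschitz. The \emph{type} $\theta(\xi)$ of $\xi\in\partial M$ is the unit vector with $\Delta(\gamma(0),\gamma(t))=t\,\theta(\xi)$ for every ray $\gamma$ to $\xi$. It depends continuously on $\xi$. The type-preserving isometries act cocompactly on $M$.

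\begin{Lem}\label{lem:roots}
Let $\Phi$ be an irreducible root system spanning a vector space $E$. If an injective linear map $\iota\colon E\to\R^N$ takes every root to a multiple of a root of $B_N$, then $\Phi$ is not exceptional.
\end{Lem}

\begin{proof}
Let $r:=\dim E$. The roots of $B_N$ in $\iota(E)$ form a root system $\Psi$ of rank $r$ whose components have type $A$ or $B$. If $\Psi$ were reducible, then $E$ would be the direct sum of two non-zero subspaces whose union contains $\Phi$. But two independent non-orthogonal roots of $\Phi$ span a plane containing a third root line, so they lie in the same summand. This contradicts the irreducibility of $\Phi$.

Hence $\Psi$ has type $A_r$ or $B_r$ and at most $r^2$ root lines. The systems $G_2$, $F_4$, $E_7$, $E_8$ have $6$, $24$, $63$, $120$ root lines, which is too many. The system $E_6$ has $36$, so $\iota$ would match them with those of $B_6$. This is impossible, because $B_6$ has four coplanar root lines and $E_6$ does not.
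\end{proof}

\begin{Prop}\label{prop:exceptional}
If $X$ has an exceptional factor, then $M=X\times\R^k$ is not quasi-isometric to a hyperconvex space.
\end{Prop}

\begin{proof}
Let $F$ be a chart and let $V$ be a mirror of $W$. The union of the flats parallel to $F(V)$ is convex and splits as $V\times Y$, and $F(\R^N)=V\times\ell$ for a line $\ell\subset Y$. Here $Y$ is a symmetric space of rank one or a geodesically complete tree. In the second case the branch points of $Y$ are coarsely dense in $\ell$, by thickness. In both cases, at each point of a coarsely dense subset of $\ell$ there starts a ray making an angle of at least $\pi/2$ with both directions of $\ell$. Its union with $\ell$ is a uniformly bi-Lipschitz tripod. Thus $F$ branches along every mirror of $W$.

The asymptotic rank of $M$ is $N$. If $M$ were quasi-isometric to a hyperconvex space, Theorem~\ref{thm:branching} would give a linear isomorphism taking all mirrors of $W$ to mirrors of $B_N$. Its inverse transpose would contradict Lemma~\ref{lem:roots}.
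\end{proof}

We turn to the construction of metrics. For the rest of this section $X$ is irreducible, and $M$ is one of the following:
\begin{enumerate}[(a)]
\item $M=X$, where $X$ has type $B_N$ or $D_N$;
\item $M=X\times\R$, where $X$ has type $A_{N-1}$.
\end{enumerate}
In both cases there is an orthonormal basis $e_1,\dots,e_N$ such that $W$ permutes the vectors $\pm e_i$. In case (b) we take $W$ to permute the coordinates, with the factor $\R$ in the direction $(1,\dots,1)$. Put
\[
d(x,y):=\|\Delta(x,y)\|_\infty,\qquad
\Xi:=\bigl\{\xi\in\partial M:\theta(\xi)\in\{\pm e_1,\dots,\pm e_N\}\bigr\}.
\]
In every chart $d$ is the $l_\infty$-distance. The set $\Xi$ is compact. We denote by $b_\xi$ the Busemann function of $\xi$ for the CAT(0) metric, normalized to vanish at a base point $o$. It is convex, and $b_\xi(x)$ is continuous in $(\xi,x)$. The following description of $d$ is well known; compare \cite{KaL}.

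\begin{Lem}\label{lem:busemann}
For all $x,y\in M$ we have $d(x,y)=\max_{\xi\in\Xi}\,(b_\xi(x)-b_\xi(y))$.
\end{Lem}

\begin{proof}
If $\gamma$ is the ray from $x$ to $\xi\in\Xi$, then $|y\gamma(t)|\ge|t\,\theta(\xi)-\Delta(x,y)|$. Subtracting $t$ and letting $t\to\infty$ gives
\[
b_\xi(x)-b_\xi(y)\le\langle\theta(\xi),\Delta(x,y)\rangle\le d(x,y).
\]
Equality holds for the endpoint of a suitable coordinate ray in a chart containing $x$ and $y$.
\end{proof}

So $d$ is a metric whose balls are convex in the CAT(0) sense. It is bi-Lipschitz equivalent to the CAT(0) metric and invariant under type-preserving isometries. From now on, balls in $M$ refer to $d$. Two points of $\partial M$ are \emph{opposite} if they are the ends of a line.

\begin{Lem}\label{lem:opposite}
Let $\xi,\eta\in\Xi$.
\begin{enumerate}[(i)]
\item If $\xi,\eta$ are not opposite, then $b_\eta$ is non-increasing along every ray to $\xi$.
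\item If $\xi,\eta$ are opposite and $\xi_m\to\xi$, $\eta_m\to\eta$ in $\Xi$, then there is a constant $C$ such that $b_{\xi_m}+b_{\eta_m}\ge-C$ on $M$ for all large $m$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (i), choose a chart in which $\xi$ and $\eta$ are the ends of coordinate rays. These are equal or orthogonal, so $b_\eta$ is bounded above on one ray to $\xi$, and hence on every such ray. A convex function on a ray which is bounded above is non-increasing.

For (ii), note that by the triangle inequality $b_{\xi_m}+b_{\eta_m}$ attains its minimum on any line from $\xi_m$ to $\eta_m$. So it suffices to find such lines meeting a fixed compact set. Let $z$ lie on a line from $\xi$ to $\eta$. For large $m$, the points $\xi_m$ and $\eta_m$ have the same types as $\xi$ and $\eta$.

If $X$ is symmetric, let $G$ be the identity component of its isometry group. The points of these two types form two flag manifolds of $G$, and the opposite pairs form a single open $G$-orbit in their product. Thus $(\xi_m,\eta_m)=g_m(\xi,\eta)$ with $g_m\to1$, and $g_mz$ lies on a line from $\xi_m$ to $\eta_m$.

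If $X$ is a building, initial segments of the rays from $z$ to $\xi_m$ and $\eta_m$ lie in a common flat. Their angle at $z$ is therefore $0$, $\pi/2$ or $\pi$. It tends to $\angle_z(\xi,\eta)=\pi$, so for large $m$ the two rays form a line.
\end{proof}

\begin{Prop}\label{prop:coarse}
The space $(M,d)$ is coarsely hyperconvex.
\end{Prop}

\begin{proof}
Assume the contrary. Since balls are compact, for every $m\ge1$ there is a finite family of points $x_i$ and radii $r_i$, depending on $m$, with $d(x_i,x_j)\le r_i+r_j$ and such that
\[
\varphi_m(x):=\max_i\,(d(x,x_i)-r_i)
\]
has minimum $s_m\ge m$. After applying isometries and passing to a subsequence, we may assume that the minimum is attained at points $z_m$ which converge. We take their limit as the base point $o$. By Lemma~\ref{lem:busemann},
\[
\varphi_m(x)=\max_{\xi\in\Xi}\,(b_\xi(x)+h_m(\xi)),\qquad\text{where }h_m(\xi):=\max_i\,(-b_\xi(x_i)-r_i).
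\]
In particular $\max h_m=\varphi_m(o)$, and $s_m\le\varphi_m(o)\le s_m+d(o,z_m)$. For all $\xi,\eta\in\Xi$ and all $i,j$ we have $b_\xi(x_j)-b_\xi(x_i)\le r_i+r_j$, that is,
\[
(-b_\xi(x_i)-r_i)+(-b_\eta(x_j)-r_j)\le-b_\xi(x_j)-b_\eta(x_j).
\]
Therefore
\begin{equation}\label{eq:pair}
h_m(\xi)+h_m(\eta)\le-\inf_M\,(b_\xi+b_\eta).
\end{equation}

The sets $A_m:=\{\xi\in\Xi:h_m(\xi)\ge s_m/2\}$ are compact and non-empty. Passing to a further subsequence, they converge in the Hausdorff topology to a compact set $A\subset\Xi$. By \eqref{eq:pair} and Lemma~\ref{lem:opposite}(ii), no two points of $A$ are opposite.

For $\xi\in A$, choose a point $y_\xi\ne o$ on the ray from $o$ to $\xi$. By Lemma~\ref{lem:opposite}(i), we have $b_\eta(y_\xi)\le0$ for all $\eta\in A$, with strict inequality for $\eta$ near $\xi$. By compactness there are finitely many of these points such that each $b_\eta$ with $\eta\in A$ is negative at one of them. Taking successive midpoints and using convexity, we obtain a single point $y$ with $b_\eta(y)<0$ for all $\eta\in A$.

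Hence there is $\eps>0$ such that $b_\eta(y)\le-\eps$ for all $\eta\in A_m$ and all large $m$. Treating $A_m$ and its complement separately, we get
\[
\varphi_m(y)\le\max\bigl\{s_m+d(o,z_m)-\eps,\ \tfrac12s_m+d(o,y)\bigr\}.
\]
For large $m$ this is less than $s_m$, a contradiction.
\end{proof}

\begin{Rem}
For buildings and for most classical symmetric spaces, results of this kind are proved by other methods in \cite{CCHO,Hir,Hae2,Hae3}. Proposition~\ref{prop:coarse} also covers the symmetric spaces of $\SL_4(\mathbb{H})$, $E_{6(-14)}$, $E_{7(-25)}$ and $E_{6(-26)}\times\R$. With Theorem~\ref{thm:JL}(ii), it shows that the invariant $l_\infty$-metric is $(N,\delta)$-hyperbolic for every symmetric space of type $B_N$ or $D_N$. This point was raised in the introduction of \cite{JL}.
\end{Rem}

In case (b) we can remove the factor $\R$ at the cost of equivariance. We pass to a hypersurface modeled on the weakly externally hyperconvex hyperplane $\{x_1=-x_2\}$.

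\begin{Prop}\label{prop:bisector}
If $X$ has type $A_{N-1}$, then $X$ is bi-Lipschitz homeomorphic to a coarsely hyperconvex space.
\end{Prop}

\begin{proof}
Let $M=X\times\R$ and let $c$ be the constant given by Proposition~\ref{prop:coarse}. Let $\xi,\eta\in\Xi$ be the ends of the rays in the directions $e_1$ and $-e_2$ in some chart, and put
\[
u:=\tfrac12(b_\eta-b_\xi),\qquad Y:=u^{-1}(0).
\]
By Lemma~\ref{lem:busemann}, the functions $b_\xi$, $b_\eta$ and $u$ are $1$-Lipschitz for $d$. Let $\tau_s$ be the translation of the factor $\R$ which adds $(s,\dots,s)$ in every chart. It moves each point by $|s|$ in the metric $d$. We have $b_\xi\circ\tau_s=b_\xi-s$ and $b_\eta\circ\tau_s=b_\eta+s$, so $u\circ\tau_s=u+s$. Thus $Y$ is the graph of a Lipschitz function on $X$, and $(Y,d)$ is bi-Lipschitz homeomorphic to $X$.

We show that $(Y,d)$ is coarsely hyperconvex with constant $2c$. As $Y$ is proper, it suffices to consider finitely many $y_i\in Y$ and radii with $d(y_i,y_j)\le r_i+r_j$. The set $Q:=\bigcap_iB(y_i,r_i+c)\subset M$ is compact and convex. Since the centers lie in $Y$, we can define
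\[
a:=\max_i\,(b_\xi(y_i)-r_i)=\max_i\,(b_\eta(y_i)-r_i).
\]
Both $b_\xi$ and $b_\eta$ are at least $a-c$ on $Q$.

Let $\gamma$ be the ray from $o$ to $\xi$ and put $R_t:=\max_i(|y_i\gamma(t)|-r_i)$, so that $R_t-t\to a$. For large $t$ we have $R_t\ge0$ and $d(y_i,\gamma(t))\le r_i+R_t$. Adding the ball $B(\gamma(t),R_t)$ to the family, we find $z_t\in Q$ with
\[
b_\xi(z_t)\le d(z_t,\gamma(t))-t\le R_t-t+c .
\]
By compactness there is $z\in Q$ with $b_\xi(z)\le a+c$, and then $u(z)\ge-c$. In the same way there is $z'\in Q$ with $u(z')\le c$. The segment from $z$ to $z'$ therefore contains a point $w\in Q$ with $|u(w)|\le c$. The point $\tau_{-u(w)}(w)$ lies in $Y$ and in every ball $B(y_i,r_i+2c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qi}]
One implication is Proposition~\ref{prop:exceptional}. If no factor is exceptional, then each factor is bi-Lipschitz homeomorphic to a coarsely hyperconvex space by Proposition~\ref{prop:coarse} or~\ref{prop:bisector}. The product of these spaces with the maximum metric is coarsely hyperconvex, hence quasi-isometric to its injective hull.
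\end{proof}

\section{The Case of Uniform Lattices}\label{sec:lattices}

The hypersurface in Proposition~\ref{prop:bisector} depends on two points at infinity, and the norm it induces on a flat through these points need not be $W$-invariant. We now show that a metric invariant under a lattice induces, at large scales, a $W$-invariant norm on almost every flat. For this we need a measure on the space of flats. For buildings of type $\tilde A_2$, such a measure and its ergodic theory were studied by Bader, Caprace and L\'ecureux \cite{BCL}.

Let $X$ be an irreducible model space of rank $N$. If $X$ is symmetric, let $G$ be the identity component of its isometry group, let $\cF$ be the $G$-orbit of a chart, and let $\Lambda\subset\R^N$ be a $W$-invariant lattice. If $X$ is a building, identify $\R^N$ with its Coxeter complex $\Sigma$ so that $0$ is a special vertex, and write the affine Weyl group as $\Lambda\rtimes W$. In this case $G$ is the group of automorphisms preserving the types of vertices, and $\cF$ is the set of type-preserving isomorphisms from $\Sigma$ onto apartments.

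In both cases $\cF$ is locally compact and the map $F\mapsto F(0)$ is proper. The group $G$ acts on $\cF$ by postcomposition, and $\Lambda\rtimes W$ acts by precomposition.

\begin{Lem}\label{lem:measure}
There is a non-zero Radon measure $\mu$ on $\cF$ which is invariant under $G$ and $\Lambda\rtimes W$ and has the following property. Let $u,u'$ be real Borel functions on $\cF$ such that $u(F)$ depends only on the chamber at infinity of $F(S)$, and $u'(F)$ only on that of $F(-S)$. If $u=u'$ almost everywhere, then $u(F\circ w)=u(F)$ for all $w\in W$ and almost all $F$.
\end{Lem}

\begin{proof}
The last assertion is a form of Hopf's argument. We treat the two kinds of spaces separately.

\medskip
\noindent\textit{Case 1.} Let $X$ be symmetric. Then $\cF$ is the quotient of $G$ by a compact subgroup, and we let $\mu$ be the image of a Haar measure. The action of $\Lambda\rtimes W$ is induced by right multiplications, so it preserves $\mu$ because $G$ is unimodular. The functions $u$ and $u'$ descend to $G/P^+$ and $G/P^-$, where $P^\pm$ are opposite minimal parabolic subgroups. By the Bruhat decomposition, $g\mapsto(gP^+,gP^-)$ is a submersion onto an open set of full measure in $G/P^+\times G/P^-$. By Fubini's theorem, $u$ is constant almost everywhere.

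\medskip
\noindent\textit{Case 2.} Let $X$ be a building, with $q_s+1$ chambers on each panel of type $s$. By an \emph{embedding} of a set of chambers of $\Sigma$ we mean a map to the chambers of $X$ that preserves the Weyl distance. Every embedding extends to an element of $\cF$; see \cite[Chapter~5]{AB}. The extension is unique on the convex hull, since a minimal gallery is determined by its type and its ends. Convex hulls of finite sets are finite.

Let $C$ be a finite convex set of chambers, and let $c'\notin C$ be $s$-adjacent to $c\in C$. By convexity, $c'$ is farther than $c$ from every chamber of $C$. So an embedding $f$ of $C$ extends to $c'$ by choosing any of the $q_s$ other chambers on the $s$-panel of $f(c)$. Thus $f$ has exactly $q_s$ extensions to the convex hull of $C\cup\{c'\}$. By induction, for non-empty finite convex sets $C\subset C'$, all embeddings of $C$ have the same number $[C':C]$ of extensions to $C'$.

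The number $n(C):=[C:\{c\}]$ does not depend on $c\in C$. Indeed, for two $s$-adjacent chambers $c,c'\in C$ both values equal $q_s[C:\{c,c'\}]$. Since $n(C')=[C':C]\,n(C)$, there is a unique measure $\mu$ on $\cF$ giving mass $1/n(C)$ to the set of extensions of each embedding of each such $C$. It is invariant under $G$ and $\Lambda\rtimes W$.

Now fix a vertex $v$ of the type of $0$ and put $\cF_v:=\{F\in\cF:F(0)=v\}$. Let $c$ be the chamber of $\Sigma$ in $S$ that contains $0$. For chambers $a,b$ containing $v$, let $\mathcal{S}_a$ be the set of embeddings of $S$ with $c\mapsto a$, and let $\mathcal{S}'_b$ be the set of embeddings of $-S$ with $-c\mapsto b$. Let $\nu_a$ be the probability measure on $\mathcal{S}_a$ for which the restriction to every finite convex set $C$ with $c\in C\subset S$ is uniformly distributed. Define $\nu'_b$ in the same way.

Two sectors at $v$ whose first chambers are opposite in the link of $v$ lie in a unique apartment \cite{Par}. Hence $\cF_v$ is the disjoint union of the sets $\mathcal{S}_a\times\mathcal{S}'_b$ over the opposite pairs $a,b$. For $C$ as above, all embeddings of $C\cup-C$ have the same mass, because they correspond bijectively to the embeddings of its convex hull. So on $\mathcal{S}_a\times\mathcal{S}'_b$ the measure $\mu$ is a positive multiple of $\nu_a\times\nu'_b$.

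By Fubini's theorem, if $a,b$ are opposite, then $u$ on $\mathcal{S}_a$ and $u'$ on $\mathcal{S}'_b$ are almost everywhere equal to a common constant. In a thick spherical building any two chambers have a common opposite \cite{AB}. Therefore $u$ is almost everywhere constant on $\cF_v$. As $W$ preserves $\cF_v$ and $\mu$, the claim follows.
\end{proof}

\begin{Prop}\label{prop:norm}
Let $\Gamma$ be a uniform lattice of a model space $X$, and let $N$ be the rank of $M=X\times\R^k$. If $\Gamma\times\Z^k$ is coarsely injective, then $\R^N$ carries a $W$-invariant norm for which it is linearly isometric to $l_\infty^N$.
\end{Prop}

\begin{proof}
Let $G$, $\cF$, $\Lambda$ and $\mu$ be the products of the above objects over the factors of $M$. For the factor $\R^k$ we take the translations, with Lebesgue measure and the lattice $\Z^k$. After passing to a subgroup of finite index, we may assume that $\Gamma':=\Gamma\times\Z^k$ acts on $M$ through $G$. It acts properly and cocompactly on $\cF$. So $\mu$ induces a finite measure on $\Gamma'\backslash\cF$ which is invariant under $\Lambda\rtimes W$.

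Let $\Gamma'$ act properly and coboundedly on the hyperconvex space $H$. Fix $x_0\in M$ and $y_0\in H$. Choose a Borel map $x\mapsto\gamma_x$ from $M$ to $\Gamma'$ such that $\gamma_xx_0$ is at bounded distance from $x$, and put $q(x):=\gamma_xy_0$. By the \v{S}varc--Milnor lemma $q$ is a quasi-isometry, and $d(q(\gamma x),\gamma q(x))$ is bounded uniformly in $\gamma$ and $x$. Hence
\[
\rho(x,y):=\sup_{\gamma\in\Gamma'}d(q(\gamma x),q(\gamma y))
\]
is a $\Gamma'$-invariant Borel pseudometric on $M$ which differs from $d(q(x),q(y))$ by a bounded amount. Since $H$ has asymptotic rank $N$, Theorem~\ref{thm:JL} shows that $\rho$ is $(N,\delta)$-hyperbolic for some $\delta$. For $F\in\cF$ and $\lambda\in\Lambda$ put
\[
\|\lambda\|_F:=\limsup_{m\to\infty}\tfrac1m\,\rho(F(0),F(m\lambda)).
\]
This is a bounded Borel function of $F$, invariant under $\Gamma'$ and under $\Lambda$.

\medskip
\noindent\textit{Step I.} We claim that for almost all $F$, the function $\|\cdot\|_F$ extends to a norm on $\R^N$ isometric to that of $l_\infty^N$.

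The functions $F\mapsto\rho(F(0),F(m\lambda))$ on $\Gamma'\backslash\cF$ form a subadditive sequence over the translation by $\lambda$. By Kingman's theorem \cite{Kin}, the upper limit above is a limit for almost all $F$. For $\lambda,\lambda'\in\Lambda$, consider the two functions of $F$ given by
\[
\tfrac1m\,\rho\bigl(F(m\lambda),F(m\lambda')\bigr)-\|\lambda'-\lambda\|_F
\quad\text{and}\quad
\tfrac1m\,\rho\bigl(F(0),F(m\lambda'-m\lambda)\bigr)-\|\lambda'-\lambda\|_F .
\]
They have the same distribution, since translation by $m\lambda$ preserves the measure. So the first one tends to $0$ in measure. As $\Lambda$ is countable, there is a sequence $m_j\to\infty$ such that, for almost all $F$,
\[
\|\lambda'-\lambda\|_F=\lim_{j\to\infty}\tfrac1{m_j}\,\rho(F(m_j\lambda),F(m_j\lambda'))\qquad\text{for all }\lambda,\lambda'\in\Lambda .
\]
Thus, for almost all $F$, the function $\|\cdot\|_F$ is symmetric, subadditive, homogeneous under positive integers and comparable to the Euclidean norm, and it defines an $(N,0)$-hyperbolic metric on $\Lambda$. By homogeneity and continuity it extends to an $(N,0)$-hyperbolic norm on $\R^N$. The claim now follows from Theorem~\ref{thm:JL}.

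\medskip
\noindent\textit{Step II.} We claim that $\|\cdot\|_F$ is $W$-invariant for almost all $F$.

Let $\lambda\in\Lambda\cap S$. If $F(S)$ and $F'(S)$ have the same chamber at infinity in every factor of $X$, then $F(m\lambda)$ and $F'(m\lambda)$ stay at bounded distance, so $\|\lambda\|_F=\|\lambda\|_{F'}$. Likewise, $\|{-\lambda}\|_F$ depends only on the chambers at infinity of $F(-S)$. By Step~I these two functions of $F$ agree almost everywhere.

Fix the components of $F$ in all factors but one factor $X_j$, and apply Lemma~\ref{lem:measure} to $X_j$. By Fubini's theorem we get $\|\lambda\|_{F\circ w}=\|\lambda\|_F$ for almost all $F$ and all $w$ in the Weyl group of $X_j$. These groups generate $W$ and preserve $\mu$, so the same holds for all $w\in W$. Since $\|\lambda\|_{F\circ w}=\|w\lambda\|_F$ and every $W$-orbit in $\Lambda$ meets $S$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattices}]
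Suppose that $\Gamma\times\Z^k$ is coarsely injective. By Proposition~\ref{prop:norm}, there are linear coordinates on $\R^N$ in which $W$ consists of signed permutations. Its reflections are then reflections in hyperplanes \eqref{eq:mirrors}. Join two indices $i,j$ if $\{x_i=x_j\}$ or $\{x_i=-x_j\}$ is a mirror of $W$. The connected components divide the coordinates into blocks, and $W$ is a product of groups acting on the separate blocks.

Consider a block of size $m$. After changing the signs of coordinates along a spanning tree, its group contains all permutations of the $m$ coordinates. It is therefore the symmetric group, of type $A_{m-1}$, or it has type $D_m$ or $B_m$. Since $D_2=A_1\times A_1$, $D_3=A_3$ and $B_1=A_1$, no irreducible factor of $W$ is exceptional, and each factor of type $A_n$ with $n\notin\{1,3\}$ is the symmetric group of a block. Every such block contributes one dimension to the fixed space of $W$, which has dimension $k$. So there are at most $k$ such factors.

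Conversely, suppose that the condition on the factors holds. Pair each factor of type $A_n$ with $n\notin\{1,3\}$ with one coordinate line of $\R^k$. Then $X\times\R^k$ is a product of lines and of spaces as in (a) and (b) of Section~\ref{sec:spaces}. Give the latter the metrics of Proposition~\ref{prop:coarse}, and give the product the maximum metric. It is coarsely hyperconvex, and $\Gamma\times\Z^k$ acts on it geometrically. The induced action on the injective hull is metrically proper and cobounded.
\end{proof}

\end{document}
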